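\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Semihyperbolicity of Artin groups]{Semihyperbolicity of Artin groups whose Euclidean parabolic subgroups are of type $\wt A$}
\author{Claude}
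\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Artin group is semihyperbolic whenever every irreducible Euclidean subdiagram of its Coxeter graph is of type $\wt A$.
There is no restriction on the dimension or on the spherical subdiagrams.
The theorem applies in particular to every Artin group whose Coxeter group is word-hyperbolic.
We embed the group in a convex cone of functions, built from complexes of modules over a preprojective algebra, and construct an equivariant coarse retraction of the cone onto the group.
The retraction locates the minimum of a function up to a spherical coset, and then uses the Garside structure of that coset to choose a point.
\end{abstract}

\maketitle

\section{Introduction}

Solutions to the word problem and the $K(\pi,1)$ conjecture for all Artin groups have recently been announced \cite{OAIpar,OAIK}.
Among the questions that remain, O'Brien \cite{OB} lists the conjugacy problem and the question of which Artin groups are CAT(0).
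Dual Artin groups give an approach to both, and the main theorem of \cite{OB} identifies the dual and standard groups in XL type.
That approach needs a lattice property which often fails \cite{MS}.
Moreover, an Artin group with no geometric CAT(0) action has been announced \cite{OAIcat}.
It is therefore natural to ask for non-positive curvature in the coarse form introduced by Alonso and Bridson \cite{AB}.

A finitely generated group is \emph{semihyperbolic} if any two of its elements can be joined by a preferred quasi-geodesic, equivariantly, so that paths with nearby endpoints stay close at all times.
CAT(0) groups and biautomatic groups are semihyperbolic, and the property accounts for much of what these two classes have in common.

Biautomaticity, and hence semihyperbolicity, is known for Artin groups of spherical type \cite{Ch}, XL type \cite{Pe}, large type \cite{HOsys} and FC type \cite{HOhelly}.
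Haettel and Huang \cite{HH} proved it for Artin groups of cyclic type, which include type $\wt A$, and for certain combinations of these.
Their result covers six of the fourteen groups associated with compact hyperbolic simplices of dimension three or four.
The conjugacy problem is also solved in dimension two \cite{HOmet}.
Our main result is the following.

\begin{maintheorem}\label{thm:A}
Let $\Gamma$ be a finite Coxeter graph with no induced subgraph of type $\wt B_n$, $\wt C_n$, $\wt D_n$, $\wt E_n$, $\wt F_4$ or $\wt G_2$.
Then the Artin group $A_\Gamma$ is semihyperbolic.
\end{maintheorem}

The hypothesis holds in spherical, large, FC and cyclic type.
It also holds in each of the following cases, in every rank:
\begin{itemize}
\item the Coxeter group $W_\Gamma$ is word-hyperbolic, which includes all fourteen simplex groups above;
\item no label equals $3$ or $4$;
\item no label equals $4$ or $6$, and there is no subdiagram of type $D_4$, which includes every claw-free simply laced graph.
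\end{itemize}
By \cite{AB} (see also \cite[Section III.$\Gamma$.4]{BH}) we obtain the following.

\begin{maincorollary}
Let $\Gamma$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item The group $A_\Gamma$ has solvable conjugacy problem and satisfies a quadratic isoperimetric inequality.
\item The centraliser of any finite subset of $A_\Gamma$ is semihyperbolic.
In particular it is finitely presented and of type $\mathrm{FP}_\infty$.
\item Every polycyclic subgroup of $A_\Gamma$ is virtually abelian and undistorted.
\end{enumerate}
\end{maincorollary}

We do not settle the case in which $\Gamma$ contains one of the excluded diagrams.
Remark~\ref{rmk:limit} identifies the one place where the hypothesis is used.

\subsection*{Outline of proof}
Assume that $\Gamma$ is connected and not spherical, with vertex set $S$.
The group $A_\Gamma$ acts on a derived category of modules over a preprojective algebra.
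An object $E$ gives a function
\[
\varphi^E\colon A_\Gamma\to\R^S,\qquad \varphi^E(z)=\sum_k q^k\dim H^k(E\cdot z),
\]
where $\dim$ is a weighted dimension vector and $q$ is a large constant.
Since direct sums of objects add these functions, we obtain a convex cone $\cF$.
It carries a natural metric and contains an orbit $(\varphi^x)_{x\in A_\Gamma}$.
The key step is the following, which is stated precisely as Theorem~\ref{thm:retraction}.

\begin{maintheorem}\label{thm:C}
For $\Gamma$ as above and as in Theorem~\ref{thm:A}, the orbit map $x\mapsto\varphi^x$ has an equivariant coarse left inverse $R\colon\cF\to A_\Gamma$.
\end{maintheorem}

The preferred path from $x$ to $y$ is then $t\mapsto R(\varphi^x+e^t\varphi^y)$, with a suitable origin of time.

One would like $R(\varphi)$ to be the point at which $\varphi$ is smallest, but $\varphi$ can be almost constant on an unbounded part of a spherical coset.
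In Section~\ref{sec:mass} we show that, on such a coset, the sublevel sets of $\varphi$ are coarsely closed under greatest common divisors.
This gives a coarsely canonical \emph{base} of the coset.
We also show that replacing a positive word by its Demazure product hardly increases $\varphi$.
So $\varphi$ can be minimised on a finite copy of the Coxeter group above the base, and there it is convex.
In Section~\ref{sec:minima} we deduce that approximate local minima persist under perturbation and are locally unique.
In Section~\ref{sec:main} we continue them over the whole cone, whose convexity rules out monodromy.

Several ingredients come from earlier work.
Weighted dimension vectors of cohomology, and their harmonic extension over spherical cosets, are the main tool of \cite{OAIK,OAIpar}.
There the degrees are compared lexicographically, whereas we need to add them.
We use no result of those papers.
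The weights $q^k$ are those of the mass functions of \cite{DHKK}, and our unfolding of $\Gamma$ is a variant of the one in \cite{HL}.
Lemma~\ref{lem:survive} is a version of the divisibility test of Brav and Thomas \cite{BT}, and Lemma~\ref{lem:convex} is the usual inequality for pseudo-Weyl polytopes \cite{Ka}.
Type $\wt A$ is handled by a non-symmetrisable Cartan matrix, as in \cite{Vi}, and the same condition on Euclidean subdiagrams occurs for this reason in \cite{DGKLM}.
Our paths are analogues of Kerckhoff's lines of minima \cite{Ke}.

\section{Coxeter groups, Artin groups and preprojective algebras}\label{sec:groups}

In this section we fix notation, choose a Cartan matrix, and recall the categorical action.

\subsection{Definitions and standard facts}
Let $\Gamma$ have vertex set $S$ and labels $m_{st}$, where $m_{st}=2$ for non-adjacent vertices.
Write $A=A_\Gamma$ and $W=W_\Gamma$, and let $d_A$ be the word metric for the generating set $S$.
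For $T\subseteq S$, let $A_T$ and $W_T$ be the subgroups generated by $T$, and let $\partial T$ be the set of vertices outside $T$ which are adjacent to $T$.
We call $T$ \emph{spherical} if $W_T$ is finite.

\begin{definition}[\cite{AB}]
The group $A$ is \emph{semihyperbolic} if there are a constant $k$, maps $\sigma_{xy}\colon[0,\infty)\to A$ and numbers $N_{xy}$, for $x,y\in A$, such that:
\begin{enumerate}
\item $\sigma_{xy}(0)=x$, and $\sigma_{xy}(t)=y$ for $t\ge N_{xy}$;
\item $\sigma_{xy}$ is a $(k,k)$-quasi-geodesic on $[0,N_{xy}]$;
\item $g\sigma_{xy}=\sigma_{gx,gy}$ for all $g\in A$;
\item $d_A(\sigma_{xy}(t),\sigma_{x'y'}(t))\le k\,(d_A(x,x')+d_A(y,y')+1)$ for all $t$.
\end{enumerate}
\end{definition}

This property passes to direct products \cite{AB} and holds in spherical type \cite{Ch}.
So from now on \emph{$\Gamma$ is connected, is not spherical, and satisfies the hypothesis of Theorem~\ref{thm:A}}.

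Let $T$ be spherical, with positive monoid $A_T^+$ and Garside element $\Delta=\Delta_T$.
The \emph{simple} elements are the positive lifts $\ul w$ of the elements $w\in W_T$.
We order each coset $zA_T$ by setting $x\preceq y$ if $x^{-1}y\in A_T^+$.
We use the following classical facts \cite{BS,De,Ch}.
\begin{itemize}
\item This order is a lattice, every nonempty subset with a lower bound has a meet, and $x\mapsto x\Delta$ is an automorphism of the order.
\item If $T\neq\emptyset$, every element of $A_T$ is $v\Delta^{-N}$ for some $N\in\Z$ and some $v\in A_T^+$ with $\Delta\not\preceq v$.
\item Every $u\in A_T^+$ has a \emph{normal form} $u_1\cdots u_N$ with nontrivial simple factors, characterised by $u_1\cdots u_k=u\wedge\Delta^k$.
A generator which left-divides $u_{k+1}\cdots u_N$ right-divides $u_k$, and consecutive factors of a normal form are again a normal form.
\item If $w^{-1}w'\in W_J$ for some $J\subseteq T$, then $\ul w^{-1}\ul{w}'\in A_J$.
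\end{itemize}
The \emph{Demazure product} $\bar u$ of $u\in A_T^+$ is the unique simple element which equals $u$ in the quotient of $A_T^+$ by the relations $s^2=s$.

\subsection{A Cartan matrix}
For $s\ne t$, put $\beta_{st}=2\cos(\pi/m_{st})$ if $m_{st}<\infty$ and $\beta_{st}=3$ otherwise.
Orient the edges of $\Gamma$ and assign distinct primes to them.
If the edge from $s$ to $t$ has prime $p$, put $\gamma_{st}=p$ and $\gamma_{ts}=p^{-1}$.
Let $B$ be the $S\times S$ matrix with entries $B_{st}=\beta_{st}\gamma_{st}$ for adjacent $s,t$, and zero elsewhere.

Inequalities between vectors are coordinatewise, and $|\cdot|$ is the maximum norm.
For $h\in\R^S_{>0}$ and $\delta\geq0$, define
\[
\kappa_s(h)=\log\frac{(Bh)_s}{2h_s},\qquad J_\delta(h)=\{s\in S:\kappa_s(h)\le\delta\}.
\]
Note that $|\kappa(h)-\kappa(h')|\le 2|\log h-\log h'|$.
Fix a positive eigenvector $h^0$ of $B$.

\begin{lemma}\label{lem:gap}
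There is $\eta\in(0,\tfrac14]$ such that $J_{2\eta}(h)$ is spherical for every $h\in\R^S_{>0}$.
In particular, $\kappa_s(h^0)>2\eta$ for all $s$.
\end{lemma}
\begin{proof}
If $T\subseteq J_{2\eta}(h)$, then the principal submatrix $B_T$ has spectral radius at most $2e^{2\eta}$.
So it suffices to show that this spectral radius $r$ exceeds $2$ when $T$ is connected and not spherical.
Let $f$ be a positive eigenvector of $B_T$.
Let $v$ be the positive unit eigenvector of the symmetric matrix $(\beta_{st})_{s,t\in T}$, taken with zero diagonal, and let $r_0$ be its eigenvalue.
Then
\[
r=\sum_{s\in T}v_s^2\frac{(B_Tf)_s}{f_s}
=\sum_{\{s,t\}}\beta_{st}\Bigl(\gamma_{st}\frac{v_s^2f_t}{f_s}+\gamma_{ts}\frac{v_t^2f_s}{f_t}\Bigr)
\ge\sum_{\{s,t\}}2\beta_{st}v_sv_t=r_0 .
\]
Equality forces $\gamma_{st}=v_tf_s/(v_sf_t)$ on every edge.
By our choice of primes, this is impossible if $T$ contains a cycle.
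Now $r_0\ge2$, with equality only if $T$ is a Euclidean diagram with finite labels, and by hypothesis such a diagram is a cycle.
The last statement holds because $\kappa_s(h^0)$ is independent of $s$, and $S$ is not spherical.
\end{proof}

\begin{remark}\label{rmk:limit}
This is the only use of the hypothesis of Theorem~\ref{thm:A}.
The excluded diagrams are trees, and for them $r=2$ for every choice of the $\gamma_{st}$.
\end{remark}

Write $\nu(f)=Bf-2f$, and let $(\alpha_s)$ be the standard basis of $\R^S$.
If $T$ is spherical then it is a forest, so $B_T$ is conjugate to $(\beta_{st})$ by a positive diagonal matrix.
Hence $2-B_T$ has a nonnegative inverse, and the formula
\[
sf=f+\nu_s(f)\alpha_s\qquad(s\in T)
\]
defines an action of $W_T$ on $\R^S$.
It is the direct sum of the geometric representation on $\R^T$, with rescaled simple roots, and a trivial representation.
For a reduced expression $w=s_1\cdots s_k$ we have
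\begin{equation}\label{eq:roots}
wf-f=\sum_{j=1}^k\nu_{s_j}(f)\,s_1\cdots s_{j-1}\alpha_{s_j}.
\end{equation}
The roots in this sum are positive.
If $s_j$ is the first occurrence of $t$, then the $j$th root has $t$-coordinate $1$.

\subsection{The action on a derived category}
Let $\Lambda=\prod_e\{1,\dots,m_e-1\}$, where $e$ runs over the edges with finite label, and put $\omega_\lambda=\prod_e\sin(\pi\lambda_e/m_e)$.
Define a graph $\widehat\Gamma$ on $S\times\Lambda$, and call $s$ the \emph{colour} of $(s,\lambda)$.
If $e=\{s,t\}$ has finite label, join $(s,\lambda)$ to $(t,\lambda')$ when $\lambda$ and $\lambda'$ differ by $\pm1$ in coordinate $e$ and agree elsewhere.
If $m_{st}=\infty$, join $(s,\lambda)$ to $(t,\lambda)$ by three edges.
Summing over the edges from a fixed vertex $(t,\lambda')$ to vertices $(s,\lambda)$ gives
\begin{equation}\label{eq:PF}
\textstyle\sum\omega_\lambda=\beta_{st}\,\omega_{\lambda'}.
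\end{equation}
So positive eigenvectors lift from $\Gamma$ to $\widehat\Gamma$.
It follows that no component of $\widehat\Gamma$ is a Dynkin diagram, while the preimage of a spherical subset is a disjoint union of Dynkin diagrams.

Let $\Pi$ be the preprojective algebra of $\widehat\Gamma$ over $\mathbb C$.
Grade it by $\Z\times\R_{>0}$, giving an arrow from colour $t$ to colour $s$ the degree $(1,\gamma_{st})$.
The relations are homogeneous of degree $(2,1)$.
By a \emph{module} we mean a finite-dimensional graded left $\Pi$-module.
Let $\cD$ be the derived category of complexes of graded $\Pi$-modules with finite-dimensional total cohomology.
A homogeneous vector of degree $(n,g)$ at the vertex $(s,\lambda)$ has \emph{weight} $g\omega_\lambda$.
For a module $M$, let $\dim_sM$ be the total weight of a homogeneous basis of its part of colour $s$.
Put $\dim M=(\dim_sM)_{s\in S}$ and $\dim_TM=\sum_{s\in T}\dim_sM$.

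We use the following results \cite[Section III.1]{BIRS}; see also \cite[Section 6]{IR}.
They are stated there for the completion of $\Pi$, and they pass to the graded setting because all the ideals and maps involved are homogeneous.
For a vertex $i$, put $I_i=\Pi(1-e_i)\Pi$.
\begin{itemize}
\item The simple right module at $i$ has a projective resolution $e_i\Pi\to\bigoplus e_j\Pi\to e_i\Pi$, with one middle summand for each edge at $i$.
\item For a reduced expression in the Weyl group of $\widehat\Gamma$, the product $I_{i_1}\cdots I_{i_k}$ depends only on the group element.
It is a tilting ideal of projective dimension at most one on either side, and multiplication identifies it with $I_{i_1}\Lt\cdots\Lt I_{i_k}$.
\end{itemize}

Let $e_s$ be the sum of the idempotents of colour $s$.
The idempotent ideal $I_s=\Pi(1-e_s)\Pi$ is the product of the corresponding $I_i$.
If $m_{st}<\infty$, the colours $s,t$ span a disjoint union of diagrams of type $A_{m_{st}-1}$.
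Both alternating products of $m_{st}$ colours give reduced expressions for its longest element.
Hence
\[
E\cdot s=I_s\Lt_\Pi E
\]
defines a right action of $A$ on $\cD$ by autoequivalences, up to isomorphism of functors.
Positive elements act by right t-exact functors.
By the resolution above, $e_t(E\cdot s)=e_tE$ for $t\ne s$, and there is a triangle of complexes of graded vector spaces
\begin{equation}\label{eq:triangle}
e_sE\to N_s(E)\to e_s(E\cdot s)\to e_sE[1].
\end{equation}
Here $N_s$ is the exact functor given by the middle terms of the resolutions.
By \eqref{eq:PF}, the space $N_s(M)$ has total weight $(B\dim M)_s$.

\begin{lemma}\label{lem:simple}
Let $T$ be spherical and $w\in W_T$.
Then $\ul w$ acts by derived tensor product with an ideal of projective dimension at most one.
If $s\in T$ and $s\not\preceq\ul w$, then $H^0(L\cdot\ul w)\ne0$ for every simple module $L$ of colour $s$.
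\end{lemma}
\begin{proof}
Let $\hat s$ be the product of the simple reflections of colour $s$, and let $\hat w$ be the resulting lift of $w$.
By \eqref{eq:PF}, the map $\alpha_{(s,\lambda)}\mapsto\omega_\lambda\alpha_s$ intertwines $\hat w$ with $w$, acting in the usual geometric representation.
So if $sw$ is longer than $w$, then $\hat w^{-1}\alpha_i$ is a positive root for every $i$ of colour $s$.
These $\alpha_i$ are orthogonal, so by induction reduced expressions lift to reduced expressions.
This proves the first statement.
It follows that $L\cdot\ul w$ has cohomology only in degrees $-1$ and $0$.
Its ungraded class is the positive root $\hat w^{-1}\alpha_i$, which proves the second.
\end{proof}

In particular, if $v$ is simple and $M_k=H^k(E)$, there are exact sequences
\begin{equation}\label{eq:ses}
0\to H^0(M_k\cdot v)\to H^k(E\cdot v)\to H^{-1}(M_{k+1}\cdot v)\to0 .
\end{equation}
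Since $I_t^2=I_t$, the module $H^0(M\cdot v)$ has no simple quotient of colour $t$ when $t$ right-divides $v$.

\begin{lemma}\label{lem:survive}
Let $T$ be spherical, let $u\in A_T^+$, and let $M$ be a module with colours in $T$.
If $M$ has a simple quotient of a colour $s\not\preceq u$, then $H^0(M\cdot u)\neq0$.
\end{lemma}
\begin{proof}
We induct on the length of the normal form $u_1\cdots u_N$, the case $N=0$ being trivial.
By right exactness and Lemma~\ref{lem:simple}, the module $M'=H^0(M\cdot u_1)$ is nonzero.
Let $t$ be the colour of one of its simple quotients.
Then $t$ does not right-divide $u_1$, so $t\not\preceq u_2\cdots u_N$.
Hence $H^0(M\cdot u)=H^0(M'\cdot u_2\cdots u_N)\neq0$.
\end{proof}

\section{The geometry of mass functions}\label{sec:mass}

In this section we define the cone $\cF$ and study its elements on spherical cosets.

Let $q>1$ be a parameter.
In Sections~\ref{sec:mass} and~\ref{sec:minima}, a \emph{constant} depends only on $\Gamma$ and the choices made so far, and in particular not on $q$.
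This also applies to the constants implicit in $O(\cdot)$ and $\lesssim$.
We always assume that $q$ exceeds a sufficiently large constant.

\subsection{The cone}
The \emph{mass function} of $E\in\cD$ is
\[
\varphi^E\colon A\to\R^S_{\ge0},\qquad\varphi^E(z)=\sum_kq^k\dim H^k(E\cdot z).
\]
We write $\varphi_s$ for a coordinate, and $\varphi_T=\sum_{s\in T}\varphi_s$.
Mass functions are closed under sums and, by regrading, under multiplication by positive real numbers.
They are also closed under the left action $(g\varphi)(z)=\varphi(g^{-1}z)$.
The coordinate $\varphi_t$ is constant on cosets of $A_{S\setminus\{t\}}$, and \eqref{eq:triangle} gives
\begin{gather}
(B\varphi(z))_s\le\varphi_s(z)+\varphi_s(zs),\label{eq:panel}\\
\varphi_s(zs)\le(B\varphi(z))_s+q^{-1}\varphi_s(z),\qquad
\varphi_s(z)\le(B\varphi(zs))_s+q\,\varphi_s(zs).\label{eq:lip}
\end{gather}

Let $E_0$ be a direct sum of simple modules, one at each vertex of $\widehat\Gamma$, graded so that $\dim E_0=h^0$.
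For $x\in A$, put $\varphi^x=x\varphi^{E_0}$.
Mass functions are subadditive on triangles, and $E\cdot x$ is an iterated extension of shifted and regraded summands of $E_0$.
So every mass function satisfies
\begin{equation}\label{eq:upper}
\varphi\lesssim|\varphi(x)|\,\varphi^x\qquad\text{for all }x\in A.
\end{equation}

\begin{definition}
Put $d(\varphi,\psi)=\inf\{r\ge 0:e^{-r}\varphi\le\psi\le e^r\varphi\}$, and let $\cF$ be the set of mass functions at finite distance from $\varphi^1$.
\end{definition}

By \eqref{eq:upper}, the set $\cF$ is an $A$-invariant convex cone containing every $\varphi^x$.

\subsection{Mass functions on spherical cosets}

\begin{lemma}\label{lem:estimates}
Let $T$ be nonempty, connected and spherical.
Let $\varphi\in\cF$ and $z\in A$.
\begin{enumerate}
\item $\varphi_T(z\Delta)\lesssim\varphi_{\partial T}(z)+q^{-1}\varphi_T(z)$.
\item $\varphi_t(z\bar u)\le\varphi_t(zu)+O(q^{-1})\,\varphi_{T\cup\partial T}(z)$ for all $u\in A_T^+$ and $t\in T$.
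\item There is $s\in T$ such that $\varphi_T(z)\lesssim\varphi_T(zu)+\varphi_{\partial T}(z)$ for all $u\in A_T^+$ with $s\not\preceq u$.
\item Every subset of $zA_T$ on which $\varphi_T$ is bounded has a lower bound.
\end{enumerate}
\end{lemma}
\begin{proof}
Translating, assume that $z=1$.
Write $\varphi=\varphi^E$ and $M_k=H^k(E)$.
We begin with three observations.

First, $\Pi/\Pi(1-\sum_{t\in T}e_t)\Pi$ is a preprojective algebra of Dynkin type, so it is finite-dimensional.
Thus there is a constant $n_0$ such that every path of length $n_0$ is a combination of paths of that length which visit a colour outside $T$.
The part of a module $M$ with colours in $T$ is therefore spanned by paths of length at most $n_0$, applied to generators with colours in $T$ and to vectors with colours in $\partial T$.
Writing $\Top M$ for the maximal semisimple quotient, we get
\begin{equation}\label{eq:top}
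\dim_TM\lesssim\dim_T\Top M+\dim_{\partial T}M .
\end{equation}
Second, \eqref{eq:triangle} gives $\dim_TH^{-1}(M\cdot v)\lesssim\dim_{T\cup\partial T}M$ for simple $v\in A_T^+$.
So the third terms of \eqref{eq:ses} contribute $O(q^{-1})\varphi_{T\cup\partial T}(1)$ to $\varphi_T(v)$.

Third, let $L$ be a simple module with colour in $T$, and let $g\in A_T$.
Then all composition factors of $H^*(L\cdot g)$ have colours in $T$ and weights within a constant factor of that of $L$.
Indeed, $T$ is a tree, so on $T$ we can write $\gamma_{st}=c_s/c_t$.
By \eqref{eq:triangle}, the ratio between $c_t$ and the $\R_{>0}$-degree of the part of colour $t$ is then the same for all $t$ and $g$.

For (1), the module $H^0(M_k\cdot\Delta)$ has no simple quotient with colour in $T$.
Apply \eqref{eq:top} to it, and use \eqref{eq:ses}.

For (2), write $u=s_1\cdots s_r$.
The ideals $I_s$ are idempotent and satisfy the braid relations, so the product $I=I_{s_r}\cdots I_{s_1}$ is the ideal by which $\bar u$ acts.
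Multiplication gives a morphism $I_{s_r}\Lt\cdots\Lt I_{s_1}\to I$ which is surjective on $H^0$.
It induces a commutative square
\[
\begin{array}{ccc}
H^k((\tau_{\le k}E)\cdot u)&\twoheadrightarrow&H^0(M_k\cdot\bar u)\\
\downarrow&&\downarrow\\
H^k(E\cdot u)&\to&H^k(E\cdot\bar u).
\end{array}
\]
The right-hand map is the inclusion in \eqref{eq:ses}.
Hence $\dim H^k(E\cdot u)\ge\dim H^0(M_k\cdot\bar u)$, and (2) follows from the second observation.

For (3), choose $s\in T$ maximising $\theta=\sum_kq^k\dim_s\Top M_k$.
By \eqref{eq:top} we have $\varphi_T(1)\lesssim\theta+\varphi_{\partial T}(1)$.
The algebra $\Pi/I_s$ is semisimple, so $Y=(\Pi/I_s)\Lt E$ is a direct sum of shifted simple modules of colour $s$.
Let $Q_k$ be the image of $M_k\to H^k(Y)$.
The triangle $\tau_{\le k}E\to E\to\tau_{>k}E$ gives an exact sequence
\[
\Tor_2(\Pi/I_s,M_{k+1})\to M_k/I_sM_k\to Q_k\to0 .
\]
Its first term embeds in $e_sM_{k+1}$, with the same weights.
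Therefore $\sum_kq^k\dim_sQ_k\ge\theta-q^{-1}\varphi_s(1)$.

Since $Q_k[-k]$ is a summand of $Y$, there is a morphism $E\to Q_k[-k]$ which is surjective on $H^k$.
By right exactness, the composite
\[
H^k((\tau_{\le k}E)\cdot u)\to H^k(E\cdot u)\to H^0(Q_k\cdot u)
\]
is surjective.
If $s\not\preceq u$, then Lemma~\ref{lem:survive} and the third observation, applied to each simple summand of $Q_k$, give $\dim_TH^k(E\cdot u)\gtrsim\dim_sQ_k$.
Thus
\[
\varphi_T(1)\lesssim\varphi_T(u)+\varphi_{\partial T}(1)+q^{-1}\varphi_T(1),
\]
and the last term can be absorbed because $q$ is large.

For (4), we may take $\varphi=\varphi^1$, since $d(\varphi,\varphi^1)<\infty$.
If $M$ has colours in $T$, then $H^0(M\cdot\Delta)=0$ by \eqref{eq:top}.
So on objects with colours in $T$, the equivalence $\Delta$ lowers the top cohomological degree by exactly one.
Consider $g=v\Delta^{-N}$, with $N\ge0$, $v\in A_T^+$ and $\Delta\not\preceq v$.
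By Lemma~\ref{lem:survive}, some summand $L$ of $E_0$ with colour in $T$ has $H^0(L\cdot v)\ne0$.
Then $H^N(L\cdot g)\ne0$, so $\varphi^1_T(g)\gtrsim q^N$.
A bound on $\varphi_T$ therefore bounds $N$ from above.
\end{proof}

The coordinates of $\varphi$ can have very different sizes, so we measure them against a reference vector.

\begin{definition}
Let $\varphi\in\cF$ and $h\in\R^S_{>0}$.
A \emph{chart} for $(\varphi,h)$ is a coset $C=zA_T$, where $T\subseteq J_1(h)$ is spherical and $\varphi_t(z)\le2h_t$ for all $t\in\partial T$.
Put
\[
C_K=\{x\in C:\varphi_t(x)\le Kh_t\text{ for all }t\in T\}.
\]
\end{definition}

The condition $T\subseteq J_1(h)$ implies that
\begin{equation}\label{eq:harnack}
h_t\lesssim h_s\quad\text{if $s$ lies in a component $T'$ of $T$ and $t\in T'\cup\partial T'$.}
\end{equation}

\begin{lemma}\label{lem:chart}
There is a constant $K_0\ge2$ such that the following hold for every chart $C$ and every $K\ge2$.
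\begin{enumerate}
\item If $x\in C_K$ and $v$ is simple, then $xv\in C_{K_0K}$.
\item The set $C_{K_0}$ is nonempty, and $C_K\Delta\subseteq C_{K_0}$ if $K\le q$.
\item Every nonempty subset of $C_K$ has a meet, and this lies in $C_{K_0K}$.
\item If $x\in C_K$ and $u\in A_T^+$, then $\varphi(x\bar u)\le\varphi(xu)+K_0Kq^{-1}h$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coset is a product over the components of $T$, and each coordinate $\varphi_t$ depends on at most one factor.
So we may assume that $T$ is connected and use \eqref{eq:harnack}.
Statement (1) follows from \eqref{eq:lip}.
Lemma~\ref{lem:estimates}(1) gives $C_K\Delta\subseteq C_{O(1+K/q)}$ for all $K$, and (2) follows by iterating this.
For (3), the meet $b$ exists by Lemma~\ref{lem:estimates}(4).
For every $s\in T$ the subset contains an element $bu$ with $s\not\preceq u$, so Lemma~\ref{lem:estimates}(3) applies at $b$.
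Statement (4) is Lemma~\ref{lem:estimates}(2).
\end{proof}

\begin{definition}
Put $K_1=4K_0^2$.
A \emph{base} of a chart $C$ is an element of $C_{K_1}$ which is a lower bound for $C_{K_0}$.
\end{definition}

\begin{lemma}\label{lem:base}
Let $C=zA_T$ be a chart for $(\varphi,h)$.
\begin{enumerate}
\item Bases exist, and any two are at distance $O(1)$.
If $C$ is also a chart for $(\varphi',h')$, and $d(\varphi,\varphi')+|\log h-\log h'|\le\log2$, then there is a common base.
\item Let $b$ be a base.
If $bu_1\cdots u_N\in C_K$, where $u_1\cdots u_N$ is a normal form and $K\ge K_1$, then $bu_1\cdots u_k\in C_{K_0K}$ for $0\le k\le N$.
\item Let $b$ be a base.
If $x\in C$, $t\in T$ and $\varphi_t(x)\le2h_t$, then
\[
\varphi_t(x)\ge\min_{w\in W_T}\varphi_t(b\ul w)-O(q^{-1})h_t .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:chart} throughout.
For (1), the meet of $C_{2K_0}$ is a base for both $(\varphi,h)$ and $(\varphi',h')$.
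Two bases satisfy $b\preceq b'\Delta$ and $b'\preceq b\Delta$.
For (2), the element in question is the meet of $bu_1\cdots u_N$ and $b\Delta^k$, which both lie in $C_K$.
For (3), the coset $xA_{T\setminus\{t\}}$ is a chart on which $\varphi_t$ is constant.
It therefore contains an element of $C_{K_0}$, which has the form $bu$ with $u\in A_T^+$.
Now compare $\varphi(bu)$ with $\varphi(b\bar u)$.
\end{proof}

We finish with the convexity of $\varphi$ on a copy of the finite Coxeter group.

\begin{lemma}\label{lem:convex}
Let $T$ be spherical, $y\in A$ and $w,w'\in W_T$.
Then
\[
\varphi(y\ul w)\ge w^{-1}w'\varphi(y\ul w').
\]
\end{lemma}
\begin{proof}
Put $p_w=w\varphi(y\ul w)$.
The lifts of $w$ and $ws$ differ by $s^{\pm1}$, so \eqref{eq:panel} shows that $p_w-p_{ws}$ is a nonnegative multiple of $w\alpha_s$.
If $w^{-1}w'=s_1\cdots s_k$ is reduced, then $w^{-1}(p_w-p_{w'})$ is therefore a nonnegative combination of the positive roots $s_1\cdots s_{j-1}\alpha_{s_j}$.
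\end{proof}

\section{Controlling approximate minima}\label{sec:minima}

In this section we define approximate local minima, and show that they are locally unique and can be improved.
Throughout, $\varepsilon>0$ is at most a sufficiently small constant, and $q^{-1}\le\varepsilon$.

\subsection{Minima lie near bases}

\begin{definition}\label{def:min}
A pair $(z,h)\in A\times\R^S_{>0}$ is an \emph{$\varepsilon$-minimum} of $\varphi\in\cF$ if:
\begin{enumerate}
\item[(M1)] $\kappa_s(h)\ge-\varepsilon$ for all $s$;
\item[(M2)] $\varphi_s(z)\le e^\varepsilon h_s$ for all $s\notin J_\varepsilon(h)$;
\item[(M3)] $\varphi\ge e^{-\varepsilon}h$ on the coset $zA_{J_{\eta/2}(h)}$.
\end{enumerate}
We say that $T$ is \emph{admissible} for $h$ if it is spherical and $J_{\eta/2}(h)\subseteq T\subseteq J_1(h)$.
\end{definition}

These conditions become weaker as $\varepsilon$ increases.
By Lemma~\ref{lem:gap}, the set $J_\eta(h)$ is admissible.
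If $(z,h)$ is an $\varepsilon$-minimum and $T$ is admissible, then $zA_T$ and $zA_{J_\varepsilon(h)}$ are charts.

\begin{lemma}\label{lem:growth}
Let $(z,h)$ be an $\varepsilon$-minimum of $\varphi$, and let $T$ be admissible.
Suppose that $y\in A$ and $w\in W_T$ satisfy $y\ul w\in zA_{J_\varepsilon(h)}$.
Then for all $w'\in W_T$ and $t\in T$,
\[
\varphi_t(y\ul w')\ge(1-O(\varepsilon))h_t .
\]
If $t$ occurs in a reduced expression for $w^{-1}w'$, then
\[
\varphi_t(y\ul w')\ge(1+\kappa_t(h)-O(\varepsilon))h_t .
\]
\end{lemma}
\begin{proof}
Put $J=J_\varepsilon(h)$.
Every linear functional on $\R^J$ is $W_J$-conjugate to a dominant one.
So we can choose $v\in W_J$ such that $g=w'^{-1}wv$ satisfies $(g\alpha_j)_t\ge0$ for all $j\in J$.
The element $y\,\ul{wv}$ lies in $zA_J$.
Hence $f=\varphi(y\,\ul{wv})-h$ satisfies $f\ge-\varepsilon h$, and $|f_s|\lesssim\varepsilon h_s$ for $s\notin J$.
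By Lemma~\ref{lem:convex} and \eqref{eq:harnack},
\[
\varphi_t(y\ul w')\ge(gh)_t+(gf)_t\ge(gh)_t-O(\varepsilon)h_t .
\]
We have $\nu_s(h)\ge2\kappa_s(h)h_s\ge-2\varepsilon h_s$ for all $s$, so \eqref{eq:roots} gives the first inequality.
It gives the second if $t$ occurs in $g$.
If $t$ occurs in $w^{-1}w'$ but not in $g$, then $t\in J$, and the second inequality follows from the first.
\end{proof}

The next proposition is the heart of the proof.
It says that enlarging the coset around a minimum does not move the base far.

\begin{proposition}\label{prop:key}
Let $(z,h)$ be an $\varepsilon$-minimum of $\varphi$.
There is $\varepsilon_1$ with $\varepsilon\le\varepsilon_1\lesssim\varepsilon$ such that the following hold for $C=zA_{J_{\varepsilon_1}(h)}$, for every admissible $T$, and for every base $b$ of $D=zA_T$.
\begin{enumerate}
\item There is $w\in W_T$ with $b\ul w\in C$.
\item The element $b$ is at distance $O(1)$ from every base of $C$.
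\item We have $\varphi\ge(1-O(\varepsilon))h$ on $D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $L$ be a large constant, to be chosen below.
The sets $J_{L^j\varepsilon}(h)$ increase with $j$.
So for some $j\le|S|$, the number $\varepsilon_1=L^j\varepsilon$ satisfies $J_{\varepsilon_1}(h)=J_{L\varepsilon_1}(h)$.
Call this set $J$.
By (M2) we have $C_K=C\cap D_K$ for $K\ge2$.

\smallskip\noindent
\emph{Claim.}
Let $K\ge K_1$, and suppose that $L$ is large in terms of $K$.
If $y=bu\in C_K$, where $u\in A_T^+$ is not simple, then some $t\in J$ right-divides $u$ and satisfies $yt^{-1}\in C_{K_0^2K}$.
\smallskip

Let $u_1\cdots u_N$ be the normal form of $u$, so that $N\ge2$.
Put $y_k=bu_1\cdots u_k$, which lies in $D_{K_0K}$ by Lemma~\ref{lem:base}(2).
Write $u_N=sv$ with $s\in T$.
Then $s$ right-divides $u_{N-1}$.
So $x=y_{N-1}s^{-1}$ is the product of $y_{N-2}$ and a simple element, and it lies in $D_{K_0^2K}$.
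Now $y=x\,ssv$, and the Demazure product of $ssv$ is $sv$.
Lemma~\ref{lem:chart}(4) gives
\[
\varphi(y_{N-1}v)\le\varphi(y)+O(K\varepsilon)h .
\]
Suppose that some $r\in T\setminus J$ occurs in the reflection $v^{-1}sv\in W_T$.
Regard $(z,h)$ as an $\varepsilon_1$-minimum, and apply Lemma~\ref{lem:growth} at $y_{N-1}$ with $w=sv$ and $w'=v$.
This gives
\[
\varphi_r(y_{N-1}v)\ge(1+L\varepsilon_1-O(\varepsilon_1))h_r .
\]
But $\varphi_r(y)\le e^\varepsilon h_r$, and the implicit constants here do not depend on $L$.
This is a contradiction for large $L$.
Hence $v^{-1}sv\in W_J$, so $sv$ is not the shortest element of its coset of $W_J$.
Thus some $t\in J$ right-divides $u_N$.
Then $yt^{-1}$ is the product of $y_{N-1}$ and a simple element, which proves the claim.

\smallskip
Let $\ell$ be the greatest length of a Garside element $\Delta_{T'}$ in $A$.
Choose $L$ so that the claim holds for all $K\le K_*=K_0^{4\ell+2}K_1$.
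We may assume that $q\ge K_*$.
Let $a$ be a base of $C$.
Then $a\Delta_J\in D_{K_0}$, so $b\preceq a\Delta_J$.
Starting from $a\Delta_J$, apply the claim as often as possible.
After $i\le2\ell+1$ steps we reach some $y\in C_{K_*}$, and then $a\preceq y\Delta_J$ by Lemma~\ref{lem:chart}(2).
Comparing exponent sums gives $i\le2\ell$.
So the process stops within $2\ell$ steps, at an element of the form $b\ul w\in C$.
This proves (1) and (2).

By Lemma~\ref{lem:growth}, we now have $\varphi(b\ul w')\ge(1-O(\varepsilon))h$ for all $w'\in W_T$.
Statement (3) follows by Lemma~\ref{lem:base}(3).
\end{proof}

\subsection{Uniqueness and existence}
For $p=(z,h)$ and $p'=(z',h')$, put
\[
\rho(p,p')=\min_I\ \max\bigl(\{2|\log h-\log h'|\}\cup\{\kappa_s(h),\kappa_s(h'):s\in I\}\bigr),
\]
where $I$ runs over the subsets of $S$ with $z^{-1}z'\in A_I$.
The Lipschitz bound on $\kappa$ shows that $\rho$ is an $A$-invariant pseudometric.

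We will use a maximum principle.
Let $J\subseteq J_1(h)$ be spherical and let $f\in\R^S$.
Since $(2-B_J)^{-1}$ is nonnegative and block diagonal, \eqref{eq:harnack} gives
\begin{equation}\label{eq:max}
f\lesssim\varepsilon h\text{ off }J\quad\text{and}\quad-\nu(f)\lesssim\varepsilon h\text{ on }J
\qquad\Longrightarrow\qquad f\lesssim\varepsilon h .
\end{equation}

\begin{proposition}\label{prop:unique}
Let $p=(z,h)$ and $p'=(z',h')$ be $\varepsilon$-minima of $\varphi$.
Suppose that $z'\in zA_{J_\eta(h)}$ and $|\log h-\log h'|\le\eta/4$, as is the case when $\rho(p,p')\le\eta/2$.
Then $\rho(p,p')\lesssim\varepsilon$.
\end{proposition}
\begin{proof}
The set $T=J_\eta(h)$ is admissible for both $h$ and $h'$, and $zA_T$ has a common base $b$.
By Proposition~\ref{prop:key}(3) for $p'$ and (M2) for $p$, we have $h'-h\lesssim\varepsilon h$ off $J_\varepsilon(h)$.
On $J_\varepsilon(h)$ we have $\nu(h)-\nu(h')\lesssim\varepsilon h$, by (M1) for $p'$.
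So \eqref{eq:max} gives $h'-h\lesssim\varepsilon h$.
By symmetry, $|\log h-\log h'|\lesssim\varepsilon$.

Proposition~\ref{prop:key}(1) gives $b\ul w\in zA_J$ and $b\ul w'\in z'A_{J'}$, where $J=J_{\varepsilon_1}(h)$ and $J'=J_{\varepsilon_1'}(h')$.
Let $I$ be the set of generators occurring in $w^{-1}w'$.
If $t\in I\setminus J'$, then $\varphi_t(b\ul w')\le e^\varepsilon h'_t$, so $\kappa_t(h)\lesssim\varepsilon$ by Lemma~\ref{lem:growth}.
Thus $\kappa(h)\lesssim\varepsilon$ on $J\cup I\cup J'$.
Since $z^{-1}z'\in A_{J\cup I\cup J'}$, the result follows.
\end{proof}

\begin{proposition}\label{prop:exist}
If $p$ is an $\varepsilon$-minimum of $\varphi$, then $\varphi$ has an $O(q^{-1})$-minimum $p'$ with $\rho(p,p')\lesssim\varepsilon$.
\end{proposition}
\begin{proof}
Write $p=(z,h)$, put $T=J_\eta(h)$, and let $b$ be a base of $D=zA_T$.
Let $H$ be the $W_T$-invariant vector which agrees with $\varphi(z)$ off $T$.
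The points $w\varphi(b\ul w)$, for $w\in W_T$, lie in $H+\R^T$.
Fix an invariant inner product on $\R^T$, and let $f$ be the point of their convex hull which is nearest to $H$.
Choose $v\in W_T$ such that $h'=v^{-1}f$ has $\nu(h')\ge0$ on $T$, and put $z'=b\ul v$.

By Lemma~\ref{lem:convex} and \eqref{eq:roots},
\begin{equation}\label{eq:lower}
\varphi(b\ul w)\ge w^{-1}f\ge h'\qquad\text{for all }w\in W_T .
\end{equation}
The choice of $f$ gives $\langle h'-H,\varphi(z')-h'\rangle\ge0$.
Here $\varphi(z')-h'\ge0$, and $\langle h'-H,\alpha_t\rangle$ is a positive multiple of $-\nu_t(h')$.
Hence $\varphi(z')$ agrees with $h'$ off the set $J'=\{t\in T:\nu_t(h')=0\}$.

By Proposition~\ref{prop:key}(3) and (M1), we can apply \eqref{eq:max} to $h-h'$ and $J'$.
By Proposition~\ref{prop:key}(1), \eqref{eq:lower} and (M2), we can apply it to $h'-h$ and $J_{\varepsilon_1}(h)$.
So $h'$ is positive and $|\log h-\log h'|\lesssim\varepsilon$.
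In particular $J_{\eta/2}(h')\subseteq T$.
Thus $p'=(z',h')$ satisfies (M1) and (M2) with no error.
By \eqref{eq:lower} and Lemma~\ref{lem:base}(3), it satisfies (M3) with error $O(q^{-1})$.
Finally, Proposition~\ref{prop:unique} bounds $\rho(p,p')$.
\end{proof}

\section{The main theorem}\label{sec:main}

In this section we construct the retraction, show that the image of a line in $\cF$ moves at a definite speed, and deduce Theorem~\ref{thm:A}.

Fix a sufficiently small $\varepsilon$, and then a sufficiently large $q$.
From now on a \emph{minimum} is an $\varepsilon$-minimum.
If $d(\varphi,\varphi')\le\varepsilon$, then a minimum of $\varphi$ is a $2\varepsilon$-minimum of $\varphi'$.
So Propositions~\ref{prop:unique} and~\ref{prop:exist} provide $\mu=O(\varepsilon)$, with $2\varepsilon\le\mu\le\eta/6$, such that the following hold whenever $d(\varphi,\varphi')\le\varepsilon$ and $p$ is a minimum of $\varphi$.
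\begin{enumerate}
\item[(E)] The function $\varphi'$ has a minimum $p'$ with $\rho(p,p')\le\mu$.
\item[(U)] Every minimum $p'$ of $\varphi'$ with $\rho(p,p')\le3\mu$ satisfies $\rho(p,p')\le\mu$.
\end{enumerate}

\subsection{Continuing minima over the cone}
A \emph{chain} is a finite sequence $(\psi_i,p_i)$, where $p_i$ is a minimum of $\psi_i\in\cF$, such that $d(\psi_i,\psi_{i+1})\le\varepsilon$ and $\rho(p_i,p_{i+1})\le\mu$.
Since $J_{2\eta}(h^0)$ is empty, $(x,h^0)$ is a minimum of $\varphi^x$.
We call a minimum \emph{principal} if it is reached by a chain starting at $(\varphi^1,(1,h^0))$.

\begin{lemma}\label{lem:monodromy}
Every $\varphi\in\cF$ has a principal minimum.
If $d(\varphi,\varphi')\le\varepsilon$, then any principal minima $p$ of $\varphi$ and $p'$ of $\varphi'$ satisfy $\rho(p,p')\le\mu$.
\end{lemma}
\begin{proof}
Line segments in $\cF$ are continuous for $d$, so existence follows from (E).

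Consider two chains of equal length with the same first term, whose $i$th functions are within $\varepsilon$ for all $i$.
By (U) and induction, their $i$th minima are within $\mu$.
Now take any two chains from $(\varphi^1,(1,h^0))$ to minima of $\varphi$, with functions $\psi_i$ and $\psi_i'$.
By repeating terms we may assume that they have equal length.
For each $\theta\in[0,1]$, consecutive functions in the sequence $(1-\theta)\psi_i+\theta\psi'_i$ are within $\varepsilon$, so (E) lifts this sequence to a chain.
Varying $\theta$ in small steps and using (U) at the final term, we see that the two minima of $\varphi$ are within $\mu$.
The statement for $\varphi'$ follows from one more application of (E) and (U).
\end{proof}

\begin{lemma}\label{lem:equivariant}
The minimum $(x,h^0)$ of $\varphi^x$ is principal for every $x\in A$.
Hence the action of $A$ preserves principal minima.
\end{lemma}
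\begin{proof}
Chains can be reversed, translated and concatenated, so it suffices to treat $x=s\in S$.
Put $c=(Bh^0)_s$, which exceeds $2h^0_s$.
We first check that $\varphi^1_s(s^m)\ge c$ for $m\ne0$.
For $m>0$, the module $H^0(E_0\cdot s^m)$ surjects onto $H^0(E_0\cdot s)$, and $\dim_sH^0(E_0\cdot s)=c$ by \eqref{eq:triangle}.
For $m<0$, note that $s^{-1}$ moves a simple module of colour $s$ up one cohomological degree, so $\varphi^1_s(s^m)\ge qh^0_s\ge c$.

Let $\psi=(1-\theta)\varphi^1+\theta\varphi^s$ with $\theta\in[0,1]$, and put $f(m)=\psi_s(s^m)$.
Then $f\ge h^0_s$, and $f(m)\ge c$ unless $m\in\{0,1\}$.
Also $f(0)+f(1)\ge c$ by \eqref{eq:panel}.
Let $h$ be obtained from $h^0$ by replacing its $s$-coordinate with $\min\{f(0),f(1),c/2\}$.
Put $z=1$ if $f(0)<c/2$, and $z=s$ otherwise.
Then $J_\eta(h)\subseteq\{s\}$, and $(z,h)$ is a minimum of $\psi$.
It is $\rho$-continuous in $\theta$, because $\kappa_s(h)=0$ at the moment when $z$ changes.
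It runs from $(1,h^0)$ to $(s,h^0)$, so subdividing $[0,1]$ gives the required chain.
\end{proof}

For $\varphi\in\cF$, let $R(\varphi)\subseteq A$ be the set of all bases of the charts $zA_{J_\eta(h)}$, as $(z,h)$ runs over the principal minima of $\varphi$.
The following is Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:retraction}
The sets $R(\varphi)$ are nonempty, and for $x\in A$ and $c>0$ they satisfy
\[
R(x\varphi)=xR(\varphi),\qquad R(c\varphi)=R(\varphi),\qquad x\in R(\varphi^x).
\]
The diameter of $R(\varphi)\cup R(\varphi')$ is bounded in terms of $d(\varphi,\varphi')$.
\end{theorem}
\begin{proof}
The first and third displayed statements follow from Lemma~\ref{lem:equivariant}.
The second holds because scaling $\varphi$ and $h$ together, in small steps, gives a chain.

For the last statement, subdividing a line segment reduces us to the case $d(\varphi,\varphi')\le\varepsilon$.
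Let $b\in R(\varphi)$ and $b'\in R(\varphi')$ come from principal minima $(z,h)$ and $(z',h')$.
These are within $\mu$ by Lemma~\ref{lem:monodromy}.
So $T=J_\eta(h)$ is admissible for both, and $zA_T=z'A_T$ has a base $b''$ common to $(\varphi,h)$ and $(\varphi',h')$.
By Lemma~\ref{lem:base}(1), $d_A(b,b'')$ is bounded.
Now apply Proposition~\ref{prop:key}(2) to $(z',h')$ and the two admissible sets $T$ and $J_\eta(h')$.
This shows that $d_A(b'',b')$ is bounded.
\end{proof}

\subsection{Paths move at a definite speed}
The next lemma says that, once the minimum of $\varphi^x+\lambda\varphi^y$ has left $x$, the second summand carries a definite share of its value.

\begin{lemma}\label{lem:speed}
There is $\delta>0$ with the following property.
Let $x,y\in A$ and $\lambda_0>0$.
Let $(z,h)$ be a principal minimum of $\varphi^x+\lambda_0\varphi^y$, and let $b$ be a base of $zA_{J_\eta(h)}$.
If $\lambda_0|\varphi^y(b)|\le\delta|h|$, then $\lambda_0|\varphi^y(x)|<1$.
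\end{lemma}
\begin{proof}
Write $\psi^\lambda=\varphi^x+\lambda\varphi^y$.
We will show that the largest coordinates of the minimum stay fixed as $\lambda$ decreases to zero.
The number $\delta$ will be small in terms of $\varepsilon$ and $q$.

Choose $\theta$ between $\varepsilon^{|S|}|h|$ and $|h|$ such that no coordinate of $h$ lies in $(\varepsilon\theta,\theta)$.
Put $U=\{s:h_s\ge\theta\}$, which is nonempty, and $V=S\setminus(U\cup\partial U)$.
The subgroups $A_U$ and $A_V$ commute.
Since $\kappa_t(h)\ge\log(1/\varepsilon)-O(1)$ for $t\in\partial U$, we have $J_\eta(h)=T\sqcup T'$ with $T\subseteq U$ and $T'\subseteq V$.
By \eqref{eq:lip}, for small $\delta$ we have
\begin{equation}\label{eq:small}
\lambda_0\varphi^y_s\le\varepsilon h_s\qquad(s\in U)
\end{equation}
on a ball of any prescribed constant radius about $b$.

\smallskip\noindent
\emph{Step 1: we have $\varphi^x_s\ge(1-O(\varepsilon))h_s$ on $zA_T$, for all $s\in U$.}
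Multiplication by $A_{T'}$ does not affect these coordinates, so we may work on $C=bA_T$.
The element $b$ is a base of $C$ for $(\psi^{\lambda_0},h)$.
Indeed, if $c\in C_{K_0}$ then $b\preceq c\Delta_{T'}$ by Lemma~\ref{lem:chart}(2), and so $b\preceq c$.

Let $a$ be a base of $C$ for $(\varphi^x,h)$.
Since $\varphi^x\le\psi^{\lambda_0}$, we can write $b\Delta_T=au_1\cdots u_N$ with $u_1\cdots u_N$ a normal form.
Suppose that $N\ge3$, and put $c=au_1\cdots u_{N-3}$.
By Lemma~\ref{lem:base}(2) and \eqref{eq:small}, we have $\psi^{\lambda_0}(c)\lesssim h$ on $T$.
Hence $b\preceq c\Delta_T$, so $u_{N-2}u_{N-1}u_N\preceq\Delta_T^2$.
This is impossible for a normal form with three factors.
So $N\le2$, and \eqref{eq:small} holds at $a\ul w$ for all $w\in W_T$.
Step 1 now follows from Proposition~\ref{prop:key}(3) for $\psi^{\lambda_0}$ and Lemma~\ref{lem:base}(3) for $\varphi^x$.

\smallskip\noindent
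\emph{Step 2: decreasing $\lambda$.}
Using (E), take a chain $(\psi^\lambda,p_\lambda)$ which starts at $(z,h)$, and in which $\lambda$ decreases from $\lambda_0$ to $0$.
Write $p_\lambda=(z_\lambda,h^\lambda)$, and let $\tilde h^\lambda$ agree with $h$ on $U$ and with $h^\lambda$ off $U$.
We claim that $z_\lambda=zu_\lambda v_\lambda$ with $u_\lambda\in A_U$ and $v_\lambda\in A_V$, and that $\tilde p_\lambda=(zv_\lambda,\tilde h^\lambda)$ satisfies
\begin{equation}\label{eq:hybrid}
\rho(p_\lambda,\tilde p_\lambda)\le M\varepsilon,
\end{equation}
where $M$ is independent of $\varepsilon$ and of the position in the chain.

Suppose that $z_\lambda\in zA_UA_V$ and $t\in\partial U$.
By (M3) for $p_\lambda$ and (M2) for $(z,h)$,
\begin{equation}\label{eq:boundary}
h^\lambda_t\le e^{\varepsilon}\psi_t^{\lambda_0}(z)\le e^{2\varepsilon}h_t,
\qquad\text{and so}\qquad
\kappa_t(\tilde h^\lambda)\ge\log(1/\varepsilon)-O(1).
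\end{equation}
The claim is trivial at the start of the chain.
Assume it at one term.
By \eqref{eq:hybrid} and \eqref{eq:boundary}, the next step of the chain uses no generator in $\partial U$.
So the next term $p_\lambda$ has the required form, and $\rho(p_\lambda,\tilde p_\lambda)\le M\varepsilon+2\mu\le\eta/2$.

We check that $\tilde p_\lambda$ is an $O(\varepsilon)$-minimum of $\psi^\lambda$, with an implicit constant independent of $M$.
By \eqref{eq:boundary}, the vector $\kappa(\tilde h^\lambda)$ is within $O(\varepsilon)$ of $\kappa(h)$ on $U$ and is large on $\partial U$.
It equals $\kappa(h^\lambda)$ on $V$.
This gives (M1), and also
\[
J_{\eta/2}(\tilde h^\lambda)\subseteq T\cup\bigl(J_{\eta/2}(h^\lambda)\cap V\bigr).
\]
The coordinates of $\psi^\lambda$ outside $U$ are unaffected by $A_U$, so for them (M2) and (M3) are inherited from $p_\lambda$.
The coordinates in $U$ are unaffected by $A_V$.
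For them, (M2) follows from $\psi^\lambda\le\psi^{\lambda_0}$, and (M3) follows from $\psi^\lambda\ge\varphi^x$ and Step 1.
Proposition~\ref{prop:unique} now gives \eqref{eq:hybrid} for a suitable $M$, which completes the induction.

\smallskip
At $\lambda=0$, Lemmas~\ref{lem:monodromy} and~\ref{lem:equivariant} give $\rho(\tilde p_0,(x,h^0))\lesssim\varepsilon$.
Since $\varepsilon$ is small, \eqref{eq:boundary} forces $\partial U=\emptyset$.
So $U=S$, because $\Gamma$ is connected.
Thus $(z,h)=\tilde p_0$ is within $O(\varepsilon)$ of $(x,h^0)$.
It follows that $J_\eta(h)=\emptyset$ and $b=z=x$.
Hence $\lambda_0|\varphi^y(x)|\le\delta|h|\le2\delta|h^0|<1$.
\end{proof}

\subsection{The bicombing}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We have already reduced to the case in which $\Gamma$ is connected and not spherical.
In this proof, constants may depend on $\varepsilon$, $q$ and $\delta$.
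By \eqref{eq:lip} and \eqref{eq:upper}, the function $F(x,y)=\log|\varphi^x(y)|$ is $A$-invariant and Lipschitz in each variable.
For $x,y\in A$ and $t\ge0$, put
\[
\psi^t_{xy}=\varphi^x+e^{t-F(y,x)}\varphi^y,\qquad
N_{xy}=\max\{1,\ F(x,y)+F(y,x)\}.
\]
By \eqref{eq:upper}, the function $\psi^0_{xy}$ is at bounded distance from $\varphi^x$.
For $t\ge N_{xy}$, the function $\psi^t_{xy}$ is likewise at bounded distance from a multiple of $\varphi^y$.

Set $\sigma_{xy}(0)=x$, and $\sigma_{xy}(t)=y$ for $t\ge N_{xy}$.
For the remaining $t$, choose $\sigma_{xy}(t)\in R(\psi^t_{xy})$.
We make these choices for $x=1$ and extend them equivariantly.
By Theorem~\ref{thm:retraction}, the point $\sigma_{xy}(t)$ is at bounded distance from $R(\psi^t_{xy})$ for every $t\ge0$.

If $d_A(x,x')$, $d_A(y,y')$ and $|t-t'|$ are all at most $1$, then $d(\psi^t_{xy},\psi^{t'}_{x'y'})$ is bounded.
So $d_A(\sigma_{xy}(t),\sigma_{x'y'}(t'))$ is bounded.
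This gives the fellow traveller property, and the upper bound required of a quasi-geodesic.

For the lower bound we may assume that $N_{xy}>1$.
Let $0<t<N_{xy}$, and put $\lambda=e^{t-F(y,x)}$.
Then $\lambda|\varphi^y(x)|>1$ and $\lambda^{-1}|\varphi^x(y)|>1$.
Let $b=\sigma_{xy}(t)$ come from the principal minimum $(z,h)$.
Apply Lemma~\ref{lem:speed} to $\varphi^x+\lambda\varphi^y$, and to its multiple $\varphi^y+\lambda^{-1}\varphi^x$.
It shows that both $|\varphi^x(b)|$ and $\lambda|\varphi^y(b)|$ exceed $\delta|h|$.
Both are at most $K_1|h|$, by (M2) and the definition of a base.
Taking logarithms,
\[
F(x,\sigma_{xy}(t))-F(y,\sigma_{xy}(t))=t-F(y,x)+O(1).
\]
The left-hand side is a Lipschitz function of $\sigma_{xy}(t)$.
Hence
\[
|t-t'|\lesssim d_A(\sigma_{xy}(t),\sigma_{xy}(t'))+1\qquad\text{for }t,t'\in[0,N_{xy}],
\]
and the paths $\sigma_{xy}$ are uniform quasi-geodesics.
\end{proof}

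\end{document}
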